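\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\mic}{\chi^{\mathrm{mic}}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\one}{\mathbf{1}}

\title{Characteristic cycles for nilpotent orbits\\ of types
$\mathrm{B}$, $\mathrm{C}$ and $\mathrm{D}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Evens and Mirkovi\'c found the characteristic cycles of the
intersection cohomology sheaves on the nilpotent cone of
$\mathfrak{sl}_n$. Their method needs a torus in the centralizer,
which distinguished orbits do not have. We use an action of Hecke
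operators on characteristic cycles to obtain a closed formula for all
microlocal multiplicities on the nilpotent cones of the symplectic and
orthogonal Lie algebras, and with it all local Euler obstructions.
\end{abstract}

\tableofcontents

\section{Introduction}

Kashiwara's index formula \cite{Kas73} expresses the Euler
characteristics of the stalks of a perverse sheaf through the
multiplicities in its \emph{characteristic cycle}. The coefficients in
the formula are MacPherson's \emph{local Euler obstructions}
\cite{Mac74}. They depend only on the singularities of the underlying
space, and they are known for few spaces.

The nilpotent cone of a complex reductive Lie algebra is a basic case.
The stalks of its intersection cohomology sheaves are given by the
Lusztig--Shoji algorithm \cite[Section 24]{Lus86}. Their
characteristic cycles matter elsewhere too. The Fourier transform
carries the Springer sheaf to Harish-Chandra's system of equations for
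invariant eigendistributions \cite{HK84}, and the components of these
cycles include those of the nilpotent commuting variety \cite{Pre03}.

Evens and Mirkovi\'c \cite{EM99} computed the characteristic cycles
for $\mathfrak{sl}_n$. They localized Euler characteristics at the
fixed points of a torus in the centralizer of a nilpotent element.
Finkelberg and Kubrak \cite{FK15} carried the method to other Poisson
varieties. In any type, localization reduces the problem to the
distinguished orbits, and says nothing about these. In type
$\mathrm{A}$ the only distinguished orbit is the open one. In the
other types the problem has, to our knowledge, remained open, apart
from cases such as the subregular orbit where the singularity is a
familiar one.

We solve the problem in types $\mathrm{B}$, $\mathrm{C}$ and
$\mathrm{D}$, in every rank and for every orbit. We do not solve it in
the exceptional types, where sixteen distinguished orbits remain
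(Section \ref{sec:general}).

Some notation is needed to describe the answer. Equip $\C^N$ with a
nondegenerate form, either symmetric or alternating. The choice
between the two is fixed throughout, and $N$ varies. Let $G_N$ be the
full isometry group and $\g_N$ its Lie algebra. Write
$\mathcal{O}_\lambda$ for the nilpotent orbit of Jordan type
$\lambda$. The trace form identifies $T^*\g_N$ with $\g_N\times\g_N$,
and the conormal variety of $\mathcal{O}_\lambda$ with
$$
\Lambda_\lambda=\overline{\{(x,y): x\in\mathcal{O}_\lambda,\ [x,y]=0\}}.
$$
Let $\mathcal{F}_N$ be the space of $G_N$-invariant functions
$\g_N\to\Q$ supported on the nilpotent cone. An example is the Euler
characteristic of the stalks of an equivariant perverse sheaf, and the
characteristic cycle of the sheaf depends only on this function. For
$F\in\mathcal{F}_N$ we have
$$
CC(F)=\sum_\lambda \mic_\lambda(F)\,\Lambda_\lambda ,
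$$
and the numbers $\mic_\lambda(F)$ are the \emph{microlocal
multiplicities}. All orbits have even dimension, so the index formula
has no signs:
\begin{equation}\label{eq:index}
F(\lambda)=\sum_\mu \Eu_\mu(\lambda)\,\mic_\mu(F).
\end{equation}
Here $F(\lambda)$ is the value of $F$ on $\mathcal{O}_\lambda$, and
$\Eu_\mu(\lambda)$ is the local Euler obstruction of
$\overline{\mathcal{O}}_\mu$ along $\mathcal{O}_\lambda$.

Call an integer \emph{good} if it is even in the symplectic case, or
odd in the orthogonal case. Let $\mathcal{A}$ be the Clifford algebra
over the polynomial ring $\Q[p_b:b\in\Z]$ with a generator $\psi_a$
for each good integer $a$, and relations
\begin{equation}\label{eq:clifford}
\psi_a\psi_b+\psi_b\psi_a=2p_{(a+b)/2}.
\end{equation}
One should think of $\psi_a$ as a Jordan block of size $a$, and of
$p_b$ as a pair of blocks of size $b$. In this way $F$ becomes a
linear functional on $\mathcal{A}$ (Section \ref{sec:clifford}). Write
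$\psi_\alpha=\psi_{\alpha_1}\cdots\psi_{\alpha_k}$, and let
$\epsilon_1,\ldots,\epsilon_k$ be the standard basis of $\Z^k$. For a
distinguished orbit $\lambda=(\lambda_1>\cdots>\lambda_k)$, Theorem
\ref{theo:dist} asserts that
\begin{equation}\label{eq:main}
\mic_\lambda(F)=\sum_{(n_{ij})}
F\Bigl(\psi_{\lambda+2\sum_{i<j}n_{ij}(\epsilon_i-\epsilon_j)}\Bigr).
\end{equation}
The sum is over non-negative integers $n_{ij}$, $i<j$, and it has
finitely many nonzero terms. Theorem \ref{theo:general} extends the
formula to all orbits.

We take our method from Arancibia Robert, Barchini and Mezo
\cite{ABM25}, who work on the flag variety of $\mathrm{G}_2$. They
turn the equivariance of $CC$ under the Weyl group \cite{Tan85} into
linear equations for the microlocal multiplicities. They solve these
starting from the smallest orbits, with the moment map excluding
unwanted components. The index formula then gives them the Euler
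obstructions.

In place of the Weyl group we use Hecke operators $E_1,\ldots,E_k$ on
$\bigoplus_N\mathcal{F}_N$, defined by parabolic induction. They make
the functions on orbits with at most $k$ Jordan blocks into a module
over the symmetric polynomials in $k$ variables. This ring is central
in the group ring of the extended affine Weyl group of
$\mathrm{GL}_k$. For $N$ of the relevant parity the module has rank
one. A solution of the equations is therefore determined by its values
on one function, and we use the indicator function of the smallest
distinguished orbit with $k$ blocks.

The difficulty is to obtain the equations when some parts of $\lambda$
are close together. In Section \ref{sec:curves} we construct families
of commuting pairs from plane curves of degree $k$. Intersecting them
with $CC(F)$ gives numbers $I_a(F)$, indexed by integer vectors $a$.
These are proportional to the microlocal multiplicities when $a$ is
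dominant, and Section \ref{sec:hecke} shows that they satisfy the
equations for every $a$. We solve the equations in Section
\ref{sec:dist}. The last two sections treat arbitrary orbits, the
Springer sheaf and the Euler obstructions.

Three ingredients have precedents. Complete intersections arise from
generic commuting nilpotent matrices in the work of Ko\v{s}ir and
Oblak \cite{KO09}. Hausel and Hitchin \cite{HH22} measure
multiplicities in the global nilpotent cone with Hecke transforms of a
section. Up to signs, the relations \eqref{eq:clifford} hold for
Jing's Hall--Littlewood operators \cite{Jin91} at the parameter $-1$,
a specialization which Kim \cite{Kim18} related to total Springer
representations.

\section{Functions on the nilpotent cone}

This section has two independent parts. The first collects the values
of a function in a generating series. The second recalls the
localization argument which removes repeated Jordan blocks.

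\subsection{Jordan types and the Clifford algebra}\label{sec:clifford}

The Jordan types for $\g_N$ are the partitions of $N$ in which every
part that is not good has even multiplicity. We call a Jordan type
\emph{distinguished} if its parts are distinct. Write $1_\mu$ for the
indicator function of $\mathcal{O}_\mu$.

More generally, let $\mu$ be a weakly decreasing finite sequence of
integers with the same condition on multiplicities. Zero and negative
entries are allowed. Decompose it as
\begin{equation}\label{eq:decomp}
\mu=\mu^\circ\cup(b_1,b_1,\ldots,b_m,b_m),
\end{equation}
where $\mu^\circ$ is strictly decreasing. The elements
$[\mu]=\psi_{\mu^\circ}p_{b_1}\cdots p_{b_m}$ form a basis of
$\mathcal{A}$ over $\Q$. If all entries of $\mu$ are good then
$[\mu]=\psi_\mu$, because $\psi_a^2=p_a$.

We regard $F\in\mathcal{F}_N$ as the following functional on
$\mathcal{A}$. If $\mu$ has non-negative entries with sum $N$, then
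$F([\mu])$ is the value of $F$ on the Jordan type obtained by deleting
the zeros. Otherwise $F([\mu])=0$.

To expand $\psi_\alpha$ in this basis, set
$$
\langle a,b\rangle=0\ \ (a>b),\qquad \langle a,a\rangle=p_a,\qquad
\langle a,b\rangle=2p_{(a+b)/2}\ \ (a<b).
$$
Wick's formula writes $\psi_\alpha$ as a sum over partial matchings of
$\{1,\ldots,k\}$. A matching contributes the product of the
$\langle\alpha_i,\alpha_j\rangle$ over its pairs $i<j$, times the
unmatched generators in decreasing order, times the sign of this
rearrangement. It contributes zero if two unmatched entries are equal.

For $\alpha,\mu\in\Z^k$ with the same sum, write $\alpha\leq\mu$ if
$\alpha_1+\cdots+\alpha_m\leq\mu_1+\cdots+\mu_m$ for all $m$.

\begin{lem}\label{lem:triangular}
The element $\psi_\alpha$ is a linear combination of the $[\mu]$ with
$\mu\in\Z^k$ and $\mu\geq\alpha$.
\end{lem}
\begin{proof}
We use induction on $k$ and on the number of pairs $i<j$ with
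$\alpha_i<\alpha_j$. If $\alpha_i<\alpha_{i+1}$, relation
\eqref{eq:clifford} gives two terms. In one the two entries are
exchanged. In the other they are replaced by two copies of their
average, which form a central factor. Both operations raise the
sequence in the order $\leq$. So does raising the subsequence of the
remaining $k-2$ entries, and so does sorting.
\end{proof}

Fix $k$ and consider the integral domain
$$
\mathcal{R}=\Q[[t_2/t_1,\ldots,t_k/t_{k-1}]][t_1^{\pm1},\ldots,t_k^{\pm1}].
$$
A homogeneous series $\sum c_\alpha t^\alpha$ belongs to $\mathcal{R}$
if the sums $\alpha_{m+1}+\cdots+\alpha_k$ are bounded below on its
support. By Lemma \ref{lem:triangular} these sums are non-negative
whenever $F(\psi_\alpha)\neq0$. We may therefore define elements of
$\mathcal{R}$ by
$$
H(F)=\sum_{\alpha}F(\psi_\alpha)\,t^\alpha,\qquad
\Delta=\prod_{i<j}(1-t_j^2/t_i^2),
$$
where $\alpha$ runs over all $k$-tuples of good integers. The element
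$\Delta$ is a unit. The series $H(F)$ depends only on the values of
$F$ on orbits with at most $k$ blocks. Modulo the $p_b$, the algebra
$\mathcal{A}$ is an exterior algebra. Hence, if $\mu$ is distinguished
with $k$ parts,
\begin{equation}\label{eq:Hdist}
H(1_\mu)=\sum_{\pi\in S_k}\mathrm{sgn}(\pi)\,t^{\pi\mu}.
\end{equation}

\subsection{Restriction to a Levi subalgebra}

The argument for the next lemma is that of \cite{EM99}. It applies to
any connected reductive group $G$.

\begin{lem}\label{lem:levi}
Let $e\in\g$ be nilpotent, let $T$ be a torus in its centralizer
$G_e$, and let $L$ be the centralizer of $T$ in $G$. For every
invariant function $F$ on the nilpotent cone,
$$
\mic_{G\cdot e}(F)=\mic_{L\cdot e}(F|_{\mathfrak{l}}).
$$
\end{lem}
\begin{proof}
Call $y\in\g_e$ generic if $(e,y)$ lies on the conormal variety of no
nilpotent orbit other than $G\cdot e$. Let $S$ be a transversal slice
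at $e$ and $B$ a small ball about $e$. For generic $y$ and small
$\delta\neq0$, stratified Morse theory \cite{GM88} gives
\begin{equation}\label{eq:morse}
\mic_{G\cdot e}(F)=F(e)-\int_{\{x\in S\cap B\,:\,(y,x-e)=\delta\}}F\,d\chi .
\end{equation}
The adjoint action map $G_e\times\mathfrak{l}_e\to\g_e$ is a
submersion at $(1,s)$ for general $s\in\mathrm{Lie}(T)$. Its image is
therefore dense, and $\mathfrak{l}_e$ contains generic elements. They
form a Zariski open set, so we may take $y\in\mathfrak{l}_e$ generic
for both $\g$ and $\mathfrak{l}$. Choose $S$ stable under $T$, and $B$
stable under its maximal compact subgroup. The integral in
\eqref{eq:morse} then equals the integral over the fixed points. This
is the corresponding integral for $\mathfrak{l}$, because
$S\cap\mathfrak{l}$ is a transversal slice there.
\end{proof}

An orbit with a repeated part $b$ meets the Levi subalgebra
$\mathfrak{gl}_b\times\g_{N-2b}$, and a distinguished orbit does not.
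It follows that
\begin{equation}\label{eq:vanish}
\mic_\lambda(1_\mu)=0\quad\text{if $\mu$ is distinguished and $\lambda$ is not.}
\end{equation}

\section{Plane curves and commuting pairs}\label{sec:curves}

We now construct the families with which characteristic cycles will be
intersected. We first prove an estimate for functions on curves close
to a union of lines. It will show that the intersections are finite,
and that in the dominant case they consist of one generic conormal
vector. In Sections \ref{sec:curves} and \ref{sec:hecke} we fix
$k\geq2$.

\subsection{Curves close to a union of lines}

Let $u,v$ be coordinates on the plane and let $\sigma(u,v)=(-u,-v)$.
Fix distinct $c_1,\ldots,c_k\in\C$ and put $f_0=\prod_i(v-c_iu)$. Call
a polynomial
$$
f=v^k+\sum_{l\geq0,\ m<k}f_{lm}u^lv^m
$$
\emph{admissible} if $\sigma f=(-1)^kf$. Write $f_+$ for the sum of
its terms of degree at least $k$, and put
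$$
\|f\|=\max_{l+m<k}|f_{lm}|^{1/(k-l-m)}.
$$

Choose disjoint closed discs about the $c_i$. Apply Rouch\'e's theorem
to $u^{-k}f(u,us)$ as a polynomial in $s$. We obtain a constant
$\eta>0$ with the following property. If $f_+=f_0$, $u\neq0$ and
$|u|\geq\|f\|/\eta$, then this polynomial has exactly one root
$s_i(u)$ in the $i$th disc. The same holds in the range $|u|\leq8$ if
$f$ has bounded degree and $f_+$ is sufficiently close to $f_0$. We
call the graphs $v=us_i(u)$ the \emph{sheets} of the curve $f=0$. For
a polynomial $g$ we put
$$
g_i(u)=g(u,us_i(u)),
$$
and we write $M_i(R)$ for the mean of $\log|g_i|$ on the circle
$|u|=R$.

\begin{lem}\label{lem:estimate}
For every $d$ there is a constant $C$ with the following property. Let
$f,g$ have degree at most $d$. Suppose that $f$ is admissible, that
$\|f\|\leq\eta$, and that the coefficients of $f_+-f_0$ have absolute
value at most $1/C$. Let $R\in\{2,6\}$, and suppose that no $g_i$
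vanishes in the annulus $R-1<|u|<R+1$. Then
\begin{enumerate}
\item $\bigl|\log|g_i(u)|-M_i(R)\bigr|\leq C$ for $|u|=R$ and all $i$;
\item if $\|f\|=\eta$, then $|M_i(R)-M_j(R)|\leq C$ for some $i\neq j$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose there are counterexamples $(f^{(n)},g^{(n)})$ with
$C=n\to\infty$. Passing to a subsequence, we may assume that they
violate the same assertion for the same $R$, and that $f^{(n)}$ tends
to some $f$ with $f_+=f_0$. Every component of the curve $f^{(n)}=0$
contains a sheet over the annulus. Hence $g^{(n)}$ vanishes on no
component, and has at most $d^2$ zeros on the curve. We may assume
that each zero converges or tends to infinity.

Let $X$ be the curve $f=0$. It is reduced. Remove from it the limits
of the zeros and the points where $\partial f/\partial v=0$. The
remainder $X^\circ$ contains the sheets over the annulus, and meets
each irreducible component of $X$ in a connected set.

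Let $\Omega$ be a connected, relatively compact open subset of
$X^\circ$. For large $n$ the implicit function theorem lets us view
$g^{(n)}$ as a holomorphic function on $\Omega$ without zeros. Divide
it by its value at a base point. By B\'ezout's theorem it is constant
or takes the value $1$ at most $d^2$ times. On a disc in $\Omega$, a
$(d^2+1)$st root of it therefore omits $0$ and some $(d^2+1)$st root
of unity. By Montel's theorem these functions form a normal family. By
Hurwitz's theorem a subsequence tends to a holomorphic function on
$\Omega$ without zeros. Along this subsequence, $\log|g^{(n)}|$ has
bounded oscillation on compact subsets of $\Omega$.

This rules out a failure of the first assertion. It also rules out a
failure of the second if some component of $X$ contains two sheets.
Otherwise the components of $X$ are lines $v=c_iu+b_i$. Each is stable
under $\sigma$, since the slopes are distinct. Hence $b_i=0$ and
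$f=f_0$, which contradicts $\|f\|=\eta$.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $f,g,C$ be as in Lemma \ref{lem:estimate}. Suppose that $f$ and
$g$ have no common zero with $0<|u|<3$, that the winding numbers $a_i$
of the $g_i$ on $|u|=2$ satisfy $a_1\geq\cdots\geq a_k$, and that
$M_{i+1}(2)>M_i(2)+C$ for all $i<k$. Then $\|f\|=0$.
\end{lem}
\begin{proof}
Otherwise $\tau=\|f\|/\eta$ lies in $(0,1]$. The polynomials
$\tau^{-k}f(\tau u,\tau v)$ and $g(\tau u,\tau v)$ satisfy the
hypotheses of the second assertion of Lemma \ref{lem:estimate} with
$R=2$. No $g_i$ vanishes for $2\tau\leq|u|\leq2$, so the means for the
rescaled pair are
$$
M_i(2\tau)=M_i(2)+a_i\log\tau .
$$
Since $\log\tau\leq0$ and $a_i\geq a_{i+1}$, these still increase by
more than $C$ at each step. This contradicts that assertion.
\end{proof}

\subsection{Families of commuting pairs}

Let $r=\lfloor N/2\rfloor$ be the rank of $\g_N$. The variety of
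commuting pairs in $\g_N$ is irreducible of dimension $\dim\g_N+r$
\cite{Ric79}. Its tangent space at a pair has dimension at most
$\dim\g_N$ plus the dimension of the joint centralizer. Call the pair
\emph{regular} if the joint centralizer has dimension $r$. The regular
pairs thus form a smooth open subset, in which the $\Lambda_\lambda$
have codimension $r$.

Suppose that a complex manifold $Y$ of dimension $r$ carries a
holomorphic family of vector spaces, each with a form and a regular
pair. Local frames give local maps from $Y$ to the variety of regular
pairs. Let $Z$ be a $G_N$-invariant cycle of codimension $r$, and
suppose that finitely many points of $Y$ map to its support. We write
$Y\cdot Z$ for the sum of the local intersection numbers. They do not
depend on the frames, and they are positive when $Z$ is effective. By
conservation of number, $Y\cdot Z$ is constant when $Y$ and $Z$ move
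in families and the intersection points stay in a compact set.

Our pairs arise as follows. Let $f,g$ be polynomials which are each
even or odd under $\sigma$. Let $D$ be a $\sigma$-stable union of
isolated points of the scheme $f=g=0$, with their scheme structure.
The Grothendieck residue defines a nondegenerate form
$$
(h,h')\longmapsto \mathrm{Res}_D\,\frac{\sigma(h)\,h'\,du\wedge dv}{fg}
$$
on $\C[D]$. It is symmetric if $fg$ is even, and alternating if $fg$
is odd. Multiplication by $u$ and $v$ gives a commuting pair $(x,y)$
in the Lie algebra of this form. Its joint centralizer is the odd part
of $\C[D]$.

Let $P$ be the set of $a\in\Z^k$ for which all $a_i+k+1$ are good. Fix
$a\in P$ with all $a_i\geq k$, and put $N=\sum a_i$. Let
$z\in(\C^\times)^k$, $J\subset\{1,\ldots,k\}$ and $|w|\leq1/16$. Put
$$
\varphi_i(u)=u^{a_i}(1-wu^2)\ \ (i\in J),\qquad
\varphi_i(u)=u^{a_i}\ \ (i\notin J).
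$$
Define $Y(a,z,J,w)$ to be the set of pairs $(f,g)$ such that
\begin{enumerate}
\item $f$ is admissible, $f_+=f_0$ and $\|f\|<\eta$;
\item $g\in\C[u,v]/(f)$ and $\sigma g=(-1)^{a_1}g$;
\item $g_i/\varphi_i$ is holomorphic for $1\leq|u|\leq\infty$, with
value $z_i$ at $\infty$.
\end{enumerate}
If $J$ is empty or $w=0$, we write $Y(a,z)$. This set has a
\emph{central point} $(f_0,g_0)$, where
$$
g_0=\sum_i z_iu^{a_i-k+1}\prod_{j\neq i}\frac{v-c_ju}{c_i-c_j}
$$
restricts to $z_iu^{a_i}$ on the $i$th line.

The projective curve $\overline{X}$ defined by $f$ is reduced and
meets the line at infinity transversally. The regular functions $g$
for which all $g_i/\varphi_i$ are holomorphic for
$1\leq|u|\leq\infty$ are the sections of a line bundle $\mathcal{L}$
on $\overline{X}$. They are represented by polynomials of degree at
most $N+2$. The degree of $\mathcal{L}$ on a component is the sum of
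the $a_i$ over its sheets. For $(f,g)\in Y(a,z,J,w)$, let $D$ be the
zero scheme of $g$ as a section of $\mathcal{L}$. It has length $N$
and lies in the affine plane.

\begin{lem}\label{lem:dimension}
The set $Y(a,z,J,w)$ is a complex manifold of dimension $r$ which
varies holomorphically with $z$ and $w$. At each of its points the odd
part of $\C[D]$ has dimension $r$.
\end{lem}
\begin{proof}
The dualizing sheaf of $\overline{X}$ is $\mathcal{O}(k-3)$, and
$\mathcal{L}^{-1}(k-2)$ has negative degree on every component. Hence
$H^1(\overline{X},\mathcal{L}(-1))=0$. The values $z_i$ can therefore
be prescribed freely, and our set is an affine bundle over the
polydisc of polynomials $f$. Both dimensions are constant in the
family, so we compute them at the central point of $Y(a,z)$.

Let $A=\C[u,v]/(f_0)$ and let $\tilde A=\C[u]^k$ be its normalization.
In degree $m<k$ the quotient $\tilde A/A$ has dimension $k-1-m$, and
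it vanishes in higher degrees. Its even and odd parts have dimensions
$$
n_0=(k-1)+(k-3)+\cdots,\qquad n_1=(k-2)+(k-4)+\cdots,
$$
and $n_0-n_1=\lfloor k/2\rfloor$. Put $n=\sum_i\lfloor a_i/2\rfloor$.

The polynomial $f$ has $n_0$ free coefficients. The fibre over $f_0$
has dimension $n-n_0$ if the $a_i$ are even, and $n-n_1$ if they are
odd. As representations of $\sigma$,
$$
[A/g_0A]=[\tilde A/g_0\tilde A]+[g_0\tilde A/g_0A]-[\tilde A/A].
$$
Hence both dimensions in the lemma equal $n$ if the $a_i$ are even,
and $n+\lfloor k/2\rfloor$ if they are odd. In either case this is
$r$.
\end{proof}

Wherever $D$ avoids the zeros of the $\varphi_i$ on the sheets over
$|u|\geq1$, the residue form gives a family of regular pairs in
$\g_N$. This covers all of $Y(a,z)$. It also covers a neighbourhood of
every point of $Y(a,z,J,w)$ at which $x$ is nilpotent, and we shall
need nothing more.

Call $z$ \emph{steep} if $|z_{i+1}|\geq\Gamma|z_i|$ for all $i<k$.
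Here $\Gamma$ is a large constant depending on $a$, which we may
enlarge finitely many times in the course of a proof. The steep
vectors form a connected set.

\begin{lem}\label{lem:compact}
Let $z$ run over a compact set of steep vectors. The following sets
are compact:
\begin{enumerate}
\item the points of the $Y(a,z)$ at which all eigenvalues of $x$ have
absolute value at most $4$;
\item the points of the $Y(a,z,J,w)$, $|w|\leq1/16$, at which $x$ is
nilpotent.
\end{enumerate}
\end{lem}
\begin{proof}
Take $R=6$ in the first case and $R=2$ in the second. Allow
$\|f\|=\eta$ for the moment. The function $g_i/\varphi_i$ has no zero
for $R-1<|u|\leq\infty$, so
\begin{equation}\label{eq:means}
M_i(R)=\log|z_i|+a_i\log R .
\end{equation}
By the first assertion of Lemma \ref{lem:estimate}, the $g_i$ are
bounded on $|u|=R$. The maximum on these circles is a norm on the
sections of $\mathcal{L}$, continuous in $f$ and $w$. The sets are
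thus closed and bounded. The second assertion excludes $\|f\|=\eta$
when $z$ is steep.
\end{proof}

A compact analytic subset of one of our manifolds is finite. For
$F\in\mathcal{F}_N$ and steep $z$ we may therefore define
$$
I_a(F)=Y(a,z)\cdot CC(F).
$$
This does not depend on $z$. We put $I_a(F)=0$ for
$F\in\mathcal{F}_{N'}$ with $N'\neq N$. The elements
$1,v,\ldots,v^{k-1}$ generate $\C[D]$ over $\C[u]$, so
$\dim\ker x\leq k$ on $Y(a,z)$. As $CC$ is local, $I_a(F)$ depends
only on the values of $F$ on orbits with at most $k$ blocks.

\subsection{The dominant case}

For $a\in P$ put
$$
\lambda(a)_i=a_i+k+1-2i .
$$
This is a bijection from the $a\in P$ with
$a_1\geq\cdots\geq a_k\geq k$ onto the distinguished Jordan types with
$k$ parts. Let $\mathfrak{m}=(u,v)$. A commuting pair makes $\C^N$
into a $\C[u,v]$-module.

\begin{prop}\label{prop:dominant}
Let $a\in P$ satisfy $a_1\geq\cdots\geq a_k\geq k$. Let
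$\lambda=\lambda(a)$, and let $z$ be steep.
\begin{enumerate}
\item The central point is the only point of $Y(a,z)$ at which $x$ is
nilpotent.
\item Its pair lies on $\Lambda_\lambda$ and on no other $\Lambda_\mu$.
\item Every pair in $\Lambda_\lambda$ satisfies
$\dim(\C^N/\mathfrak{m}^k\C^N)\geq k(k+1)/2$.
\end{enumerate}
Consequently $I_a=\kappa_a\,\mic_\lambda$ for a positive integer
$\kappa_a$.
\end{prop}
\begin{proof}
If $x$ is nilpotent at $(f,g)\in Y(a,z)$, then \eqref{eq:means} and
Lemma \ref{lem:rigid} give $f=f_0$. Each $g_i$ is then a polynomial
vanishing only at $0$, so $g=g_0$. This proves the first assertion.

Now let $(x,y)$ be any commuting pair in $\g_N$ which is close to the
central pair and has $x$ nilpotent. The module $\C^N$ is still cyclic.
Its annihilator $I$ is $\sigma$-stable, because $x$ and $y$ are
skew-adjoint. Choose monomials of degree less than $k$ in $v$ which
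form a basis of $\C[u,v]/(f_0,g_0)$. They also form a basis modulo
$I$. Subtract from $f_0$ and $g_0$ their expansions in this basis
modulo $I$. We obtain $f,g\in I$, close to $f_0,g_0$ and of degree at
most $N+k$, with $f$ admissible.

The resultant of $f$ and $g$ with respect to $v$ has $N$ zeros in
$|u|<3$. Over this disc the scheme $f=g=0$ is therefore the one
defined by $I$, and it lies over $u=0$. The winding numbers of the
$g_i$ on $|u|=2$ are the $a_i$, and the means are close to those in
\eqref{eq:means}. Lemma \ref{lem:rigid} gives $\|f\|=0$. Hence the
$s_i$ extend holomorphically to $u=0$, and $g_i$ is $u^{a_i}$ times a
unit whose value at $0$ is close to $z_i$.

Over $\C[[u]]$, the module $\C^N$ is the cokernel of multiplication by
$g$ on $\C[[u]][v]/(f)$. In the basis $1,v,\ldots,v^{k-1}$ this
operator has matrix
$$
U^{-1}S^{-1}\,\mathrm{diag}(g_1,\ldots,g_k)\,SU,\qquad
U=\mathrm{diag}(1,u,\ldots,u^{k-1}),
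$$
where $S=(s_i^{\,j-1})$ is a Vandermonde matrix, invertible over
$\C[[u]]$. By the Cauchy--Binet formula, every $m\times m$ minor
vanishes to order at least
\begin{equation}\label{eq:order}
a_{k-m+1}+\cdots+a_k-m(k-m)=\lambda_{k-m+1}+\cdots+\lambda_k .
\end{equation}
The minor in the last $m$ rows and first $m$ columns is
$$
u^{-m(k-m)}\sum_{|T|=m}\pm\frac{V_TV_{T^c}}{\det S}\prod_{i\in T}g_i ,
$$
where $V_T$ is the Vandermonde determinant of the $s_i$ with $i\in T$.
In the coefficient of order \eqref{eq:order}, steepness makes the term
$T=\{k-m+1,\ldots,k\}$ larger than the sum of the others. So the bound
is attained for each $m$, and $x$ has Jordan type $\lambda$. Pairs
with $x\in\mathcal{O}_\mu$ are dense in $\Lambda_\mu$, and the second
assertion follows.

For the same nearby pairs we have $f\in\mathfrak{m}^k$. Write
$g=\sum_{j<k}\gamma_j(u)v^j$. Since $S$ is invertible and all
$a_i\geq k$, each $u^j\gamma_j(u)$ is divisible by $u^k$. Thus
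$g\in\mathfrak{m}^k$ as well, and $I\subset\mathfrak{m}^k$. The
inequality in the third assertion therefore holds on a nonempty open
subset of $\Lambda_\lambda$ in the classical topology. It is a Zariski
closed condition and $\Lambda_\lambda$ is irreducible, so it holds
everywhere.

Finally, $\kappa_a$ is the local intersection number of $Y(a,z)$ with
$\Lambda_\lambda$ at the central point.
\end{proof}

\section{Hecke operators and the characteristic cycle map}
\label{sec:hecke}

Define $E_j:\mathcal{F}_N\to\mathcal{F}_{N+2j}$ by
$$
(E_jF)(x)=\int_W F\bigl(x|_{W^\perp/W}\bigr)\,d\chi ,
$$
where $W$ runs over the isotropic subspaces of $\ker x$ of dimension
$j$. We compute the effect of $E_j$ first on the values of $F$, and
then on its characteristic cycle. The two computations produce the
same equations. We write $\one_J=\sum_{i\in J}\epsilon_i$ and
$\one=(1,\ldots,1)$, and $e_j$ for the $j$th elementary symmetric
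polynomial in $t_1^2,\ldots,t_k^2$.

\subsection{The action on functions}

\begin{prop}\label{prop:heckeH}
The operators $E_j$ commute, and $H(E_jF)=e_jH(F)$. If $[\mu]$ is a
basis element with $\mu\in\Z^k$, then
$(E_kF)([\mu])=F([\mu-2\cdot\one])$.
\end{prop}
\begin{proof}
For a scalar $q$, the assignments
$$
\psi_a\mapsto\psi_a+q\psi_{a-2},\qquad
p_b\mapsto p_b+2qp_{b-1}+q^2p_{b-2}
$$
respect \eqref{eq:clifford}. They define commuting endomorphisms
$\Phi_q$ of $\mathcal{A}$. All three assertions follow from
\begin{equation}\label{eq:phi}
\sum_j q^j(E_jF)([\mu])=F(\Phi_q[\mu]).
\end{equation}
The entries of $\mu^\circ$ differ by at least $2$. Hence each product
obtained by expanding $\Phi_q[\mu]$ is already a multiple of a basis
element. If $\mu$ has a negative entry, both sides of \eqref{eq:phi}
vanish.

Otherwise let $x$ have type $\mu$. Following \eqref{eq:decomp}, split
the space orthogonally into single Jordan blocks of distinct sizes and
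sums $B\oplus B^*$ of two dual isotropic blocks. Consider the torus
generated by one group $\C^\times$ for each sum $B\oplus B^*$, and by
the cocharacter of an $\mathfrak{sl}_2$-triple adapted to the
splitting. It acts on $x$ by scalars, so it preserves the integrand
defining $E_jF$. Its weights on $\ker x$ are distinct. The integral is
therefore a sum over those isotropic $W$ which are spanned by kernels
of Jordan blocks.

Choosing the kernel of a single block changes its size from $a$ to
$a-2$. Choosing one kernel in $B\oplus B^*$ changes $(b,b)$ to
$(b-1,b-1)$, and choosing both changes it to $(b-2,b-2)$. A choice is
unavailable or fails to be isotropic exactly when it would create a
negative entry. This proves \eqref{eq:phi}.
\end{proof}

\subsection{The action on characteristic cycles}

We use the following specialization theorem \cite{Sab85, Gin86}. Let
$(x,\varepsilon)\mapsto F_\varepsilon(x)$ be a constructible function
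on $\g_N\times\C$. The limit of the cycles $CC(F_\varepsilon)$ as
$\varepsilon\to0$ is the characteristic cycle of its nearby cycle
function at $\varepsilon=0$. We also recall that nearby cycles commute
with proper direct images.

\begin{prop}\label{prop:heckeI}
Let $a\in P$ have all $a_i\geq k+2$. Then
\begin{equation}\label{eq:heckeI}
I_a(E_jF)=\sum_{|J|=j}I_{a-2\cdot\one_J}(F),\qquad 1\leq j\leq k.
\end{equation}
\end{prop}
\begin{proof}
We may assume $F\in\mathcal{F}_N$ with $N+2j=\sum a_i$. The proof
moves $j$ eigenvalues of $x$, together with their negatives, from zero
to infinity.

Define $F_\varepsilon$ by the same integral as $E_jF$, but over the
isotropic $W$ of dimension $j$ on which $x$ acts by the scalar
$\varepsilon$. This function is a proper direct image from the
manifold of triples $(W,x,\varepsilon)$. Locally in $W$, that manifold
is a product in which $\varepsilon$ and $x|_{W^\perp/W}$ are
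independent coordinates. The nearby cycle function is therefore
$F_0=E_jF$, and
$$
CC(E_jF)=\lim_{\varepsilon\to0}CC(F_\varepsilon).
$$
For $\varepsilon\neq0$, the subspace $W$ must be the full
$\varepsilon$-eigenspace of $x$. The cycle $CC(F_\varepsilon)$ is then
the $G_{N+2j}$-saturation of
\begin{equation}\label{eq:product}
(\{\varepsilon\}\times\mathfrak{gl}_j)\times CC(F),
\end{equation}
a cycle of commuting pairs in the Levi subalgebra
$\mathfrak{gl}_j\times\g_N$. By the first part of Lemma
\ref{lem:compact}, for steep $z$ we have
$$
I_a(E_jF)=Y(a,z)\cdot CC(F_4).
$$

At a point of this intersection, $D$ is the union of a scheme over
$u=0$, a subscheme $D'$ of length $j$ of the line $u=4$, and
$\sigma D'$. The line meets the curve in $k$ reduced points. So $D'$
consists of the points on the sheets indexed by some $J$ with $|J|=j$.

Near such a point the eigenvalues of $x$ fall into three groups, close
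to $4$, $-4$ and $0$. The commuting variety of $\g_{N+2j}$ is then
locally the product of a smooth factor and the commuting varieties of
$\mathfrak{gl}_j$ and $\g_N$. On $Y(a,z)$, the
$\mathfrak{gl}_j$-component of $x$ is diagonal in a suitable frame.
Its entries are the simple zeros near $4$ of the $g_i$, $i\in J$. The
scheme-theoretic inverse image of the first factor in
\eqref{eq:product} is therefore given by $g_i(4)=0$ for $i\in J$.
These equations define
$$
Y(a-2\cdot\one_J,\,z',\,J,\,1/16),
$$
where $z_i'=-16z_i$ for $i\in J$ and $z_i'=z_i$ otherwise. By Lemma
\ref{lem:dimension} this has codimension $j$ in each affine fibre, so
the equations are independent. Thus $Y(a,z)$ is transversal to the
first factor. Along the intersection, the $\g_N$-component of the pair
is the pair attached to the smaller family. Hence
$$
Y(a,z)\cdot CC(F_4)=\sum_{|J|=j}Y(a-2\cdot\one_J,z',J,1/16)\cdot CC(F).
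$$
We may assume that each $z'$ is steep. The second part of Lemma
\ref{lem:compact} allows us to move $w$ from $1/16$ to $0$, and this
gives \eqref{eq:heckeI}.
\end{proof}

For arbitrary $a\in P$ we now set
$$
I_a(F)=I_{a+2h\cdot\one}(E_k^hF),\qquad h\gg0 .
$$
The case $j=k$ of \eqref{eq:heckeI} shows that this is independent of
$h$ and agrees with the earlier definition. Since the $E_j$ commute,
\eqref{eq:heckeI} holds for all $a\in P$. By the last assertion of
Proposition \ref{prop:heckeH}, $I_a(F)$ still depends only on orbits
with at most $k$ blocks.

\begin{lem}\label{lem:series}
The series $I(F)=\sum_{a\in P}I_a(F)\,t^a$ belongs to $\mathcal{R}$,
and $I(E_jF)=e_jI(F)$.
\end{lem}
\begin{proof}
The identity restates \eqref{eq:heckeI}. For the first claim, suppose
$I_a(F)\neq0$ and put $b=a+2h\cdot\one$ with $h$ large. For steep $z$
there is a point $(f,g)\in Y(b,z)$ at which $x$ lies in the closure of
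the support of $E_k^hF$. This $x$ has at most $k$ blocks. By
Proposition \ref{prop:heckeH} it satisfies the closed condition
$\dim\ker x^{2h}\geq2hk$.

It follows that the matrix of multiplication by $g$ on the free
$\C[u]$-module $\C[u,v]/(f)$ is divisible by $u^{2h}$. The trace of
its $(k-m)$th exterior power is thus a polynomial divisible by
$u^{2h(k-m)}$. On $|u|=2$ this trace is an elementary symmetric
function of the $g_i$. By \eqref{eq:means} and Lemma
\ref{lem:estimate}, the term $g_{m+1}\cdots g_k$ is larger than the
sum of the others. The trace therefore has $b_{m+1}+\cdots+b_k$ zeros
in the disc. Hence $a_{m+1}+\cdots+a_k\geq0$ for every $m$.
\end{proof}

\section{Computing the multiplicities along distinguished orbits}
\label{sec:dist}

We can now solve the equations of the previous section. The following
theorem is formula \eqref{eq:main} in generating form.

\begin{theo}\label{theo:dist}
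Let $\lambda$ be a distinguished Jordan type for $\g_N$ with $k$
parts, and let $F\in\mathcal{F}_N$. Then $\mic_\lambda(F)$ is the
coefficient of $t^\lambda$ in
$$
H(F)\prod_{1\leq i<j\leq k}\bigl(1-t_j^2/t_i^2\bigr)^{-1}.
$$
\end{theo}

For $k\leq1$ the orbit is open in the nilpotent cone and the assertion
is $\mic_\lambda(F)=F(\lambda)$. We assume $k\geq2$, and begin by
computing one value of $I$. Put $a^0=k\cdot\one$ in the orthogonal
case and $a^0=(k+1)\cdot\one$ in the symplectic case. The Jordan type
$\delta=\lambda(a^0)$ is then $(2k-1,\ldots,3,1)$ or
$(2k,\ldots,4,2)$.

\begin{lem}\label{lem:base}
We have $H(1_\delta)=t^\delta\Delta$ and
$I(1_\delta)=\kappa_{a^0}\,t^{a^0}$.
\end{lem}
\begin{proof}
The first identity is \eqref{eq:Hdist} combined with the Vandermonde
formula. Proposition \ref{prop:dominant} gives
$I_{a^0}(1_\delta)=\kappa_{a^0}$. Suppose that $I_a(1_\delta)\neq0$.
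Put $b=a+2h\cdot\one$ and $\theta=\delta+2h\cdot\one$, with $h$ large.

On orbits with at most $k$ blocks, $E_k^h1_\delta$ equals $1_\theta$.
If $\mu$ has at most $k$ parts and $\mic_\mu(1_\theta)\neq0$, then
$\mu\leq\theta$, and $\mu$ is distinguished by \eqref{eq:vanish}. Thus
$\mu$ has $k$ parts and $\mu_i\leq\mu_1-2(i-1)\leq\theta_i$, which
forces $\mu=\theta$. Consequently
$$
I_a(1_\delta)=Y(b,z)\cdot\Lambda_\theta .
$$

At a point $(f,g)$ of this intersection, the third assertion of
Proposition \ref{prop:dominant} shows that the ideal $(f,g)$ lies in
$\mathfrak{m}^k$. So $f=f_0$, and the point is central. Rescaling both
members of the pair preserves $\Lambda_\theta$, and replaces $z_i$ by
$z_i\tau^{b_i}$. Renumber the lines so that $b$ becomes a weakly
decreasing vector $b^+$, keeping equal entries in their original
order. If $z$ was steep enough and $\tau$ is small, the new vector is
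steep for the new numbering. The second assertion of Proposition
\ref{prop:dominant} now gives $\lambda(b^+)=\theta$. Hence $b$ is
constant and $a=a^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:dist}]
Note that $N\equiv|\delta|$ modulo $2$. For large $n$, consider in
$\mathcal{F}_{N+2n}$ the functions obtained by applying monomials in
$E_1,\ldots,E_k$ to $F$, and those obtained by applying them to
$1_\delta$. The number of partitions of $n$ into at most $k$ parts is
asymptotic to $cn^{k-1}$, where $c=1/(k!\,(k-1)!)$. So is the length
of each of our two lists.

The number of Jordan types for $\g_{N+2n}$ with at most $k$ parts is
also asymptotic to $cn^{k-1}$. Indeed, pad each type with zeros to
length $k$. Those with all entries good give the main term. The others
have a repeated entry, and there are $O(n^{k-2})$ of them.

The two lists together are therefore linearly dependent on the orbits
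with at most $k$ blocks. By Proposition \ref{prop:heckeH} and Lemma
\ref{lem:series}, there are polynomials $Q,Q'$ in $e_1,\ldots,e_k$,
not both zero, with
$$
Q\,H(F)=Q'\,H(1_\delta),\qquad Q\,I(F)=Q'\,I(1_\delta).
$$
Since $H(1_\delta)\neq0$, we have $Q\neq0$. Since $\mathcal{R}$ is an
integral domain, it follows that $I(F)H(1_\delta)=H(F)I(1_\delta)$.
Lemma \ref{lem:base} turns this into
$$
I(F)=\kappa_{a^0}\,t^{a^0-\delta}\,H(F)/\Delta .
$$

Write $\lambda=\lambda(a)$, so that $\lambda=a-a^0+\delta$. By
Proposition \ref{prop:dominant}, the coefficients of $t^a$ give
$$
\kappa_a\,\mic_\lambda(F)=\kappa_{a^0}\,[t^\lambda]\bigl(H(F)/\Delta\bigr).
$$
This holds for every $F\in\mathcal{F}_N$. For $F=1_\lambda$ the
multiplicity on the left is $1$, and the coefficient on the right is
$1$ by Lemma \ref{lem:triangular}. Hence $\kappa_a=\kappa_{a^0}$, and
the theorem follows.
\end{proof}

\section{Characteristic cycles in the case of an arbitrary orbit}
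\label{sec:general}

It remains to drop the assumption that the orbit is distinguished.
After doing so we specialize to the Springer sheaf, and say what is
left in the exceptional types.

\begin{theo}\label{theo:general}
Let $\lambda=\lambda^\circ\cup(b_1,b_1,\ldots,b_m,b_m)$ be a Jordan
type for $\g_N$, decomposed as in \eqref{eq:decomp}. Let $k$ be the
number of parts of $\lambda^\circ$. For every $F\in\mathcal{F}_N$,
$$
\mic_\lambda(F)=\sum_{(n_{ij})}
F\Bigl(p_{b_1}\cdots p_{b_m}\,
\psi_{\lambda^\circ+2\sum_{i<j}n_{ij}(\epsilon_i-\epsilon_j)}\Bigr),
$$
where the sum is over non-negative integers $n_{ij}$,
$1\leq i<j\leq k$.
\end{theo}
\begin{proof}
Apply Lemma \ref{lem:levi} with
$\mathfrak{l}=\mathfrak{gl}_{b_1}\times\cdots\times
\mathfrak{gl}_{b_m}\times\g_{|\lambda^\circ|}$. Take $e$ regular in
each general linear factor and of type $\lambda^\circ$ in the last.
Near $e$, the nilpotent cone of $\mathfrak{l}$ is the product of a
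smooth variety of even dimension with the nilpotent cone of
$\g_{|\lambda^\circ|}$. On this product $F$ is pulled back from the
function $F^\circ$ given by
$F^\circ(\xi)=F(p_{b_1}\cdots p_{b_m}\xi)$ for $\xi\in\mathcal{A}$.
Hence $\mic_\lambda(F)=\mic_{\lambda^\circ}(F^\circ)$, and Theorem
\ref{theo:dist} applies.
\end{proof}

In type $\mathrm{D}$, a function may be invariant only under the
special orthogonal group. If $\lambda^\circ$ is empty, the same proof
shows that its multiplicity along a component of $\mathcal{O}_\lambda$
is its value there. Otherwise $\mathcal{O}_\lambda$ is connected, and
averaging the function over $G_N$ does not change the multiplicity.
Theorem \ref{theo:general} thus gives the characteristic cycle of
every intersection cohomology sheaf of a nilpotent orbit, with any
local system, in terms of its stalks.

For the Springer sheaf the stalks can be eliminated. Its function
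$\mathrm{Spr}$ takes a nilpotent $x$ to the Euler characteristic of
its Springer fibre. For $1\leq i<j\leq k$ put
$$
\begin{array}{lll}
\omega_{ij}=\dfrac{t_i^2+t_j^2}{t_i^2-t_j^2}, & \omega_{i,k+1}=1
 & \text{in the symplectic case},\\[3ex]
\omega_{ij}=\dfrac{2t_it_j}{t_i^2-t_j^2}, & \omega_{i,k+1}=t_i
 & \text{in the orthogonal case}.
\end{array}
$$
Let $\omega$ be the alternating matrix over $\mathcal{R}$ with these
entries, of size $k$ or $k+1$, whichever is even.

\begin{cor}\label{cor:springer}
Let $\lambda$ be distinguished with $k$ parts, and let $r\geq1$ be the
rank. Then $\mic_\lambda(\mathrm{Spr})$ is the coefficient of
$t^\lambda$ in
$$
(t_1^2+\cdots+t_k^2)^r\,\mathrm{Pf}(\omega)/\Delta
$$
in types $\mathrm{B}$ and $\mathrm{C}$, and half of this coefficient
in type $\mathrm{D}$.
\end{cor}
\begin{proof}
Let $F$ be the function $1$ on $\g_{N-2r}=0$. At a nilpotent $x$, the
function $E_1^rF$ is the Euler characteristic of the variety of
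$x$-stable complete isotropic flags. This is $\mathrm{Spr}$ in types
$\mathrm{B}$ and $\mathrm{C}$, and $2\,\mathrm{Spr}$ in type
$\mathrm{D}$. In Wick's formula for $F(\psi_\alpha)$, every matched
pair must give a multiple of $p_0$. There is at most one unmatched
generator, which must be $\psi_0$ or $\psi_1$. Summing over $\alpha$
gives $H(F)=\mathrm{Pf}(\omega)$. Now apply Proposition
\ref{prop:heckeH} and Theorem \ref{theo:dist}.
\end{proof}

In an exceptional Lie algebra, Lemma \ref{lem:levi} and Theorem
\ref{theo:dist} give the multiplicity along every orbit whose
Bala--Carter Levi subalgebra has only classical factors. The other
orbits reduce to the distinguished orbits of the five exceptional
algebras. The regular orbits are open. The slice to a subregular orbit
is a Kleinian singularity of type $\mathrm{D}$ or $\mathrm{E}$, whose
generic hyperplane section is a cusp. By \eqref{eq:morse}, the
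multiplicity there is the sum of the regular and subregular values of
$F$. We have not computed the multiplicities along the other sixteen
distinguished orbits, which lie in $\mathrm{F}_4$, $\mathrm{E}_6$,
$\mathrm{E}_7$ and $\mathrm{E}_8$.

\section{Local Euler obstructions}

Put $c(\lambda,\mu)=\mic_\lambda(1_\mu)$. Theorem \ref{theo:general}
and Wick's formula express this integer as an explicit finite sum. The
matrix $(c(\lambda,\mu))$ is unitriangular for the closure order, and
by \eqref{eq:index} its inverse is $(\Eu_\mu(\lambda))$. This
determines all local Euler obstructions in types $\mathrm{B}$,
$\mathrm{C}$ and $\mathrm{D}$. One part of the answer has a familiar
form.

\begin{cor}
Let $\lambda=\delta+2\nu$ and $\mu=\delta+2\nu'$ be distinguished
Jordan types for $\g_N$, both with $k$ parts. Then $c(\lambda,\mu)$ is
the Kostka number $K_{\nu'\nu}$, and $\Eu_\mu(\lambda)$ is the
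coefficient of the Schur function $s_\nu$ in the monomial symmetric
function $m_{\nu'}$.
\end{cor}
\begin{proof}
By \eqref{eq:Hdist} and Weyl's character formula,
$H(1_\mu)/\Delta=t^\delta s_{\nu'}(t_1^2,\ldots,t_k^2)$. This gives
$c(\lambda,\mu)$. An entry of the inverse matrix is an alternating sum
over chains from $\lambda$ to $\mu$. By \eqref{eq:vanish}, only chains
of distinguished types contribute. Every type between $\lambda$ and
$\mu$ has $k$ parts, so we obtain the inverse of the Kostka matrix.
\end{proof}

We end with two examples. For $\lambda=(5,3,1)$ in $\mathfrak{so}_9$,
only $\psi_5\psi_3\psi_1$, $\psi_7\psi_1\psi_1$ and
$\psi_9\psi_{-1}\psi_1$ contribute to \eqref{eq:main}. The last of
these equals $2[9,0,0]-[9,1,-1]$. Therefore
$$
\mic_{(5,3,1)}(F)=F(5,3,1)+F(7,1,1)+2F(9),
$$
and $\Eu_{(9)}(5,3,1)=-2$.

In $\mathfrak{sp}_{12}$, the orbits whose closures contain
$\mathcal{O}_{(6,4,2)}$ are
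$$
(6,4,2),\ (6,6),\ (8,2,2),\ (8,4),\ (10,1,1),\ (10,2),\ (12).
$$
With rows $\lambda$ and columns $\mu$ in this order, the matrices
$(c(\lambda,\mu))$ and $(\Eu_\mu(\lambda))$ are
$$
\begin{bmatrix}
1&1&1&2&2&1&4\\
0&1&0&0&0&0&0\\
0&0&1&0&0&0&0\\
0&0&0&1&0&1&1\\
0&0&0&0&1&0&0\\
0&0&0&0&0&1&1\\
0&0&0&0&0&0&1
\end{bmatrix}
\quad\text{and}\quad
\begin{bmatrix}
1&-1&-1&-2&-2&1&-3\\
0&1&0&0&0&0&0\\
0&0&1&0&0&0&0\\
0&0&0&1&0&-1&0\\
0&0&0&0&1&0&0\\
0&0&0&0&0&1&-1\\
0&0&0&0&0&0&1
\end{bmatrix}.
$$

These values admit two checks. First, removing a column as in
\cite{KP82} identifies the singularity of $(10,1,1)$ along $(6,4,2)$
with that of $(9)$ along $(5,3,1)$. Both examples give $-2$ for its
Euler obstruction. Second, $CC(\mathrm{Spr})$ is the limit of the
conormal bundles of regular semisimple orbits. So
$I_{a^0}(\mathrm{Spr})$ is the degree of the characteristic polynomial
of $x$, viewed as a quasi-homogeneous map on $Y(a^0,z)$. The
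coordinates have weights $(2,2,2,2)$ in the first example and
$(2,2,2,2,2,4)$ in the second, and B\'ezout's theorem gives degrees
$24$ and $360$. Corollary \ref{cor:springer} gives the same two
numbers.

\end{document}
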